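\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\intr}{\mathrm{int}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Ct}{\mathcal{C}_t}

\title{Approximating monotone functions by monotone circuits\\ via local correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

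\begin{document}
\maketitle

\begin{abstract}
We show that every monotone Boolean function on $n$ bits is $\eps$-approximated under the uniform distribution by a \emph{monotone} circuit of size $n^{O(\sqrt n/\eps)}$, and that such a circuit can be learned in the same time. The exponent is optimal up to a factor of $O(\log n)$. Bshouty and Tamon (JACM '96) reached this size with circuits that use negations. For monotone circuits, the best bound we know of was $2^{n-\Omega_\eps(\sqrt n)}$, due to Blais et al.\ (ICALP '14). We also construct monotone \emph{formulas} of size $2^{\tilde O(n^{3/4}/\sqrt\eps)}$, extend both bounds to all product distributions on the cube, and give a proper agnostic learner for circuits with $t$ negations that runs in nearly optimal time $2^{\tilde O(2^t\sqrt n/\eps)}$.

The starting point is the local correction method of Lange, Rubinfeld and Vasilyan (FOCS '22). It makes an approximator exactly monotone on the middle layers of the cube, and once this is done the negations can be removed with an extension of Berkowitz's theorem on slice functions. To obtain formulas, we carry out both steps in small depth.
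\end{abstract}

\section{Introduction}

\textbf{Approximation by monotone circuits.} This paper is about the following question.
\begin{center}
\textit{Let $f:\zo^n\to\zo$ be an arbitrary monotone function. How many AND and OR gates, with no negations, does it take to agree with $f$ on all but an $\eps$ fraction of the inputs?}
\end{center}
For exact computation, counting shows that $2^{n-O(\log n)}$ gates are needed, with or without negations. Bshouty and Tamon \cite{BT96} showed thirty years ago that approximation is far cheaper when negations are allowed: $n^{O(\sqrt n/\eps)}$ gates suffice. Their circuit takes the sign of a weighted sum of parities. For monotone circuits, the best bound we have found in the literature is $2^{n-\Omega_\eps(\sqrt n)}$, achieved by the monotone DNFs of Blais, H{\aa}stad, Servedio and Tan \cite{BHST14}. The proper learners of \cite{LRV22,LV23} leave this gap open. Their hypotheses are monotone as functions, but the circuits that compute them use negations, and a monotone function with small circuits can require exponentially large monotone circuits \cite{Tar88}.

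We show that the answer is $2^{\tilde\Theta(\sqrt n/\eps)}$. Monotone circuits of size $n^{O(\sqrt n/\eps)}$ always suffice and can be learned from random examples (Theorem~\ref{thm:circuits}). Size $2^{\Omega(\sqrt n/\eps)}$ is necessary for $n^{-1/6}\le\eps\le 1/5$, even with negations (Proposition~\ref{prop:lower}). The upper bound holds under every product distribution on the cube, up to logarithmic factors in the exponent.

\medskip\noindent
\textbf{Approximation by monotone formulas.} In the worst case, even explicit monotone functions can require monotone formulas of size $2^{\Omega(n)}$ \cite{PR17}. We show that this never happens on average under a product distribution. Every monotone function is $\eps$-approximated by a monotone formula of depth $\tilde O(n^{3/4}/\sqrt\eps)$ (Theorem~\ref{thm:formulas}). As far as we know, this is the first bound of $2^{o(n)}$ on the size of such formulas. We do not know whether the exponent $3/4$ can be lowered to $1/2$. However, a lower bound with any exponent above $1/2$ would separate $\mathsf{P/poly}$ from nonuniform $\mathsf{NC}^1$ (Remark~\ref{rem:barrier}).

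\medskip\noindent
\textbf{Learning circuits with few negations.} Blais et al.\ \cite{BCO15} learn circuits with $t$ negations in time $n^{O(2^t\sqrt n/\eps)}$, and they prove a nearly matching lower bound. Their learner is improper. We give a learner that runs in time $2^{\tilde O(2^t\sqrt n/\eps)}$, outputs a circuit with at most $t$ negations, and has error $\opt+\eps$ in the agnostic model (Theorem~\ref{thm:few}).

\subsection{Removing negations via local correction.}

\textbf{The monotone interior.} Berkowitz \cite{Ber82} showed that negations give only a polynomial advantage on a single layer of the cube. Now take a band $H$ of $w+1$ consecutive layers and an arbitrary function $c$. The \emph{interior} of $c$ accepts a point $x\in H$ if $c$ accepts every point of $H$ that is at or above $x$. We give a recurrence that computes the interior by a monotone circuit, at the cost of a factor $n^{w+O(1)}$ in size and an \emph{additive} $O(w\log n)$ in depth. For monotone $c$, the size bound is a recent lemma of Karde\c{s} \cite{Kar26}. A band of height $O(\sqrt{n\log(1/\eps)})$ contains all but an $\eps$ fraction of the cube, so this cost is affordable.

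\medskip\noindent
\textbf{Why a corrector is needed.} The interior is not robust to errors. Suppose $c$ equals $1$ everywhere except on the top layer of $H$. Then $c$ is close to the constant $1$, yet its interior vanishes on all of $H$. So we cannot simply take the interior of the Bshouty--Tamon approximator. We need an approximator that has a small circuit and has no violation of monotonicity anywhere in $H$.

This is what the key idea of Lange, Rubinfeld and Vasilyan \cite{LRV22} provides. They repair all violations in $H$ with a local computation algorithm, and then hard-wire that algorithm into the circuit. Our bound for circuits follows by chaining \cite{BT96}, \cite{LRV22} and the size bound above. For that bound, our contribution is the connection between these results. The bound for formulas needs more.

\subsection{Our shallow corrector.}

Each point of $H$ can be comparable to $\Delta=2^{\tilde\Theta(\sqrt n)}$ others. The corrector of \cite{LRV22} relies on Ghaffari's algorithm \cite{Gha22}, which simulates on the order of $\log\Delta$ rounds of a distributed computation. Each round costs depth $\log\Delta$, so a direct simulation gives no depth bound below $n$.

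We use only $k$ rounds. In each round we erase the points that take part in many violations, and at the end we take the interior of what is left. This costs depth $\tilde O(k\sqrt n)$, but it can multiply the error by $2k\Delta^{1/k}$. To absorb this loss we change the target. We replace $f$ by a nearby monotone function $g$, obtained by smoothing and rounding, which a polynomial threshold function of degree $O(\lambda\sqrt n/\eps)$ approximates with error $O(e^{-\lambda})$. The two costs balance when $k$ and $\lambda$ are both about $n^{1/4}$.

\subsection{Other related work}

Slice functions and pseudo-complements are surveyed in \cite{Weg87,Dun88}. The closest result to our Theorem~\ref{thm:interior} is Lemma 5.1 of Karde\c{s} \cite{Kar26}, which is derived from Dunne's pseudo-complement criterion and is used there for exact computation with bands of constant height. That construction nests one copy of the circuit per layer, so it multiplies the depth by about $w$. Our recurrence avoids this.

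The shallow corrector is assembled from known ideas. The link between vertex covers of the violation graph and distance to monotonicity appears in \cite{FLN02}. Erasing a cover and then extending is the approach of the local filters of \cite{LLRV25}. Deleting vertices by degree class is the vertex cover algorithm of Parnas and Ron \cite{PR07}. On general graphs, a loss of $\Delta^{\Omega(1/k)}/k$ in $k$ rounds is unavoidable \cite{KMW16}. Rounding a polynomial at a random threshold is from \cite{KKMS08}.

Negations are known to help DNF approximators \cite{BHST14}, and Rossman \cite{Ros15} proves correlation bounds against monotone $\mathsf{NC}^1$ under product distributions. Conditional hardness of learning by monotone circuits, under general distributions, is shown in \cite{CRGS26}. Functions with few negations are also studied under the name $k$-monotone functions \cite{CGG17,Bla24}. Those works give improper learners, and testers that are efficient in samples or queries. For $t=0$, Lange and Vasilyan \cite{LV23} give an agnostic learner whose hypothesis is a monotone function, and we use it as a black box.

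\subsection{Organization of this paper}

Section~\ref{sec:prelim} fixes notation and states the results we import. Section~\ref{sec:main} states our two constructions and derives all the main results from them. Section~\ref{sec:constructions} gives the constructions. Standard arguments are collected in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation (circuits and distances)}

Throughout, $n\ge2$ and $0<\eps\le1/2$, and $\tilde O$ hides factors polylogarithmic in $n/\eps$. We write $\preceq$ for the coordinatewise order on $\zo^n$, $|x|$ for the Hamming weight, and $e_i$ for the $i$th unit vector. For Boolean functions, $\norm{f-g}=\Pr_x[f(x)\ne g(x)]$ with $x$ uniform.

Circuits have AND and OR gates of fan-in two, NOT gates, and constants. A circuit is \emph{monotone} if it has no NOT gates. A circuit of depth $d$ unfolds into a formula of size at most $2^d$. The threshold function $\Th_j$ equals $1$ when at least $j$ of its inputs are $1$. On $m$ inputs, it has a monotone circuit of size $\poly(m)$ and depth $O(\log m)$ that can be built in polynomial time \cite{AKS83}. We write $\Ct$ for the class of functions computed by circuits with at most $t$ NOT gates, so $\mathcal C_0$ is the class of monotone functions.

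\subsection{Agnostic learning setting}

An agnostic learner receives independent pairs $(x,y)$ from a distribution on $\zo^n\times\zo$ in which $x$ is uniform. The error of a hypothesis $h$ is $\err(h)=\Pr[h(x)\ne y]$, and $\opt$ is the smallest error of a function in the class being learned. Success probabilities can be amplified by repeating the learner and testing its outputs on fresh examples.

\subsection{Bands of the hypercube}

\begin{definition}[Band]
For integers $0\le a\le b\le n$, the set $H=\{x:a\le|x|\le b\}$ is a \textbf{band} of \textbf{height} $b-a$. We write $H^n_\eps$ for the band of all $x$ with $\big||x|-n/2\big|\le\sqrt{(n/2)\ln(2/\eps)}$.
\end{definition}

The band $H^n_\eps$ has height $O(\sqrt{n\log(1/\eps)})$. By Hoeffding's inequality, it misses at most an $\eps$ fraction of the cube.

\begin{definition}[Interior]
Let $H=\{x:a\le|x|\le b\}$ and $c:\zo^n\to\zo$. The \textbf{interior} $\intr_H(c)$ is the Boolean function that accepts $x$ if and only if $|x|\ge a$ and $c(y)=1$ for every $y\succeq x$ with $|y|\le b$.
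\end{definition}

The interior is always monotone. If $c$ is monotone on $H$, then $\intr_H(c)$ agrees with $c$ on $H$.

\subsection{Known results about correction and learning}

A local computation algorithm (LCA) \cite{RTVX11,ARVX12} has a random seed and oracle access to an input. It answers queries about an output and keeps no memory between queries. Once the seed is fixed, it therefore computes a fixed function.

\begin{theorem}[{Local correction \cite[Section 3]{LRV22}}]\label{thm:lrv}
There is an LCA that, given oracle access to $c:H^n_\eps\to\zo$, answers queries to a function $c_{\rm mon}:H^n_\eps\to\zo$. Its seed length and its time per query are $n^{O(\sqrt{n\log(1/\eps)})}$. With probability at least $1-2^{-10n}$ over the seed, $c_{\rm mon}$ is monotone on $H^n_\eps$, and every monotone $g$ disagrees with $c_{\rm mon}$ on at most as many points of $H^n_\eps$ as it disagrees with $c$.
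\end{theorem}

\begin{theorem}[\cite{BT96}]\label{thm:bt}
Given uniform examples labeled by a monotone $f$, one can find in time $n^{O(\sqrt n/\eps)}$ a circuit $c$ such that $\norm{c-f}\le\eps$ with probability at least $3/4$.
\end{theorem}

\begin{theorem}[\cite{LV23}, including its extension to randomized labels]\label{thm:lv}
In the agnostic setting for $\mathcal C_0$, one can find in time $2^{\tilde O(\sqrt n/\eps)}$ a circuit, possibly with negations, that with probability at least $2/3$ computes a monotone function of error at most $\opt+\eps$.
\end{theorem}

\begin{theorem}[\cite{BCO15}]\label{thm:bco}
Let $t\le\frac1{28}\log_2n$ and $n^{-1/12}\le\eps\le2/5$. Learning $\Ct$ to error $\eps$ under the uniform distribution requires $2^{\Omega(2^t\sqrt n/\eps)}$ membership queries. For $t=0$ this holds for $n^{-1/6}\le\eps\le2/5$.
\end{theorem}

The last fact is essentially Markov's theorem \cite{Mar58}, in the form used in \cite{BCO15}. We prove it in Appendix~\ref{app:markov}.

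\begin{fact}\label{fact:markov}
Let $K=2^{t+1}-1$. Every $h\in\Ct$ equals $m_1\oplus\dots\oplus m_K$ for some monotone functions $m_1\ge\dots\ge m_K$. Conversely, the parity of $K$ bits sorted in nonincreasing order is computed by a circuit with $O(K)$ gates, $t$ of which are NOT gates.
\end{fact}

\section{Main result and consequences}\label{sec:main}

The results of this section rest on two constructions, both given in Section~\ref{sec:constructions}.

\begin{theorem}[Monotone circuits for the interior]\label{thm:interior}
Let $H$ be a band of height $w$, and let $c$ be any function computed by a circuit of size $s$ and depth $d$. Then $\intr_H(c)$ has a monotone circuit of size $(s+1)\,n^{w+O(1)}$ and depth $d+O((w+1)\log n)$. This circuit can be built in time polynomial in the size bound.
\end{theorem}

\begin{theorem}[Shallow correction]\label{thm:shallow}
Let $H$ be a band of height $w\ge1$, let $\Delta=(n+1)^w$, and let $k\ge1$ be an integer. For every function $c$ computed by a circuit of depth $d$, there is a monotone circuit $M$ of depth $d+O(k\log\Delta)$ such that, for every monotone $g$,
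\[
\big|\{x\in H:M(x)\ne c(x)\}\big|\;\le\;2k\Delta^{1/k}\cdot\big|\{x\in H:c(x)\ne g(x)\}\big|.
\]
\end{theorem}

We first bound how much negations can ever help an approximator of a monotone function.

\begin{proposition}[Negation removal]\label{prop:removal}
There is a randomized algorithm that, given a circuit $c$ of size $s$, outputs a monotone circuit $M$ of size $(s+1)\,n^{O(\sqrt{n\log(1/\eps)})}$ in time polynomial in this bound. With probability at least $1-2^{-10n}$, every monotone $g$ satisfies $\norm{M-g}\le\norm{c-g}+\eps$.
\end{proposition}

\begin{proof}
Let $H=H^n_\eps$, and draw a seed for the LCA of Theorem~\ref{thm:lrv}. With the seed fixed, the LCA is a deterministic algorithm that runs in time $T=n^{O(\sqrt{n\log(1/\eps)})}$ and makes at most $T$ calls to $c$. Hence there is a circuit of size $\poly(T)+Ts$ that computes $c_{\rm mon}$ on $H$. Apply Theorem~\ref{thm:interior} to this circuit to obtain $M$.

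Suppose the LCA succeeds. Then $c_{\rm mon}$ is monotone on $H$, so $M=c_{\rm mon}$ on $H$. It follows that any monotone $g$ disagrees with $M$ on at most $\norm{c-g}\cdot2^n$ points of $H$. At most $\eps2^n$ points lie outside $H$.
\end{proof}

\begin{theorem}[Monotone circuit approximators]\label{thm:circuits}
For every monotone $f:\zo^n\to\zo$ there is a \textbf{monotone circuit} $M$ of size $n^{O(\sqrt n/\eps)}$ with $\norm{M-f}\le\eps$. Such a circuit can be found from uniform examples labeled by $f$ in time $n^{O(\sqrt n/\eps)}$, with probability at least $2/3$.
\end{theorem}

\begin{proof}
Run the learner of Theorem~\ref{thm:bt} with accuracy $\eps/2$. Apply Proposition~\ref{prop:removal} to its output with parameter $\eps/2$, and take $g=f$. The size and time bounds follow because $\sqrt{\log(2/\eps)}=O(1/\eps)$.
\end{proof}

\begin{proposition}[Optimality]\label{prop:lower}
For $n^{-1/6}\le\eps\le1/5$, there is a monotone function for which every $\eps$-approximating circuit, monotone or not, has size $2^{\Omega(\sqrt n/\eps)}$.
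\end{proposition}

\begin{proof}
Suppose every monotone function is $\eps$-close to a circuit of size $s\ge n$. There are $2^{O(s\log s)}$ such circuits. By Hoeffding's inequality and a union bound, the one with the fewest mistakes on $O(s\log s/\eps^2)$ uniform examples has error at most $2\eps$ with high probability. This is a learner for monotone functions, so Theorem~\ref{thm:bco} gives $s\log s/\eps^2=2^{\Omega(\sqrt n/\eps)}$. The bound on $s$ follows.
\end{proof}

For formulas we need an approximator whose distance from monotonicity is much smaller than its distance from $f$. The next lemma is proved in Appendix~\ref{app:smoothing}.

\begin{lemma}[Smoothing]\label{lem:smoothing}
Let $f$ be monotone and let $1\le\lambda\le n$. There are a monotone Boolean function $g$ and a circuit $c$ of depth $O(\lambda\sqrt n\log n/\eps)$ such that $\norm{f-g}\le\eps/4$ and $\norm{g-c}\le6e^{-\lambda}$.
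\end{lemma}

\begin{theorem}[Monotone formula approximators]\label{thm:formulas}
For every monotone $f:\zo^n\to\zo$ there is a \textbf{monotone formula} $M$ of depth $O(n^{3/4}\log^2n/\sqrt\eps)$ with $\norm{M-f}\le\eps$.
\end{theorem}

\begin{proof}
The OR of the minterms of $f$ has depth $n+O(\log n)$. So we may assume that $n$ is large and that $\eps\ge n^{-1/2}$. Let $H=H^n_{\eps/4}$, let $w$ be its height, and let $\Delta=(n+1)^w$. Then $\ln\Delta=O(\sqrt n\log^{3/2}n)$. Set
\[
\lambda=10\,n^{1/4}\sqrt\eps\,\ln n,\qquad k=\lceil2\ln\Delta/\lambda\rceil.
\]
For large $n$ we have $10\ln n\le\lambda\le n$ and $k\le n$. Also $\Delta^{1/k}\le e^{\lambda/2}$. Take $g$ and $c$ from Lemma~\ref{lem:smoothing}, and apply Theorem~\ref{thm:shallow} to $c$ to obtain $M$.

If $M(x)\ne f(x)$, then one of four things happens: $x\notin H$; or $x\in H$ and $M(x)\ne c(x)$; or $c(x)\ne g(x)$; or $g(x)\ne f(x)$. Therefore
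\[
\norm{M-f}\le\frac\eps4+2ke^{\lambda/2}\cdot6e^{-\lambda}+6e^{-\lambda}+\frac\eps4
\le\frac\eps2+18ne^{-\lambda/2}\le\frac\eps2+\frac{18}{n^4}\le\eps.
\]
The depth of $M$ is
\[
O\!\left(\frac{\lambda\sqrt n\log n}{\eps}+\log\Delta+\frac{\log^2\Delta}{\lambda}\right)
=O\!\left(\frac{n^{3/4}\log^2n}{\sqrt\eps}\right).
\]
Unfolding $M$ gives a monotone formula of the same depth.
\end{proof}

\begin{remark}[A barrier for lower bounds]\label{rem:barrier}
Suppose $\mathsf{P/poly}$ equals nonuniform $\mathsf{NC}^1$. Applying this to the circuit value problem shows that every circuit of size $s\ge n$ has an equivalent circuit of depth $O(\log s)$. In particular, the monotone function produced by Theorem~\ref{thm:circuits} has a circuit of depth $O(\sqrt n\log n/\eps)$, possibly with negations. By Theorem~\ref{thm:interior}, its interior with respect to $H^n_\eps$ has \emph{monotone} depth $O(\sqrt n\log n/\eps)$, and this interior is $2\eps$-close to $f$. So for constant error, any lower bound of $\omega(\sqrt n\log n)$ on the depth of monotone approximators would separate the two classes, even if the hard function is not explicit.
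\end{remark}

\begin{corollary}[Product distributions]\label{cor:product}
Let $\mu$ be any product distribution on $\zo^n$. Every monotone function is approximated with error at most $\eps$ under $\mu$ by a monotone circuit of size $2^{\tilde O(\sqrt n/\eps)}$, and by a monotone formula of depth $\tilde O(n^{3/4}/\sqrt\eps)$.
\end{corollary}

The proof simulates biased bits by uniform ones and is given in Appendix~\ref{app:product}. We now turn to learning with a prescribed number of negations. We restrict to $2^t\le\sqrt n$, since for larger $t$ the time bound below exceeds $2^n$.

\begin{theorem}[Proper agnostic learning with few negations]\label{thm:few}
Let $2^t\le\sqrt n$. In the agnostic setting for $\Ct$, there is an algorithm that runs in time $2^{\tilde O(2^t\sqrt n/\eps)}$ and outputs a \textbf{circuit with at most $t$ NOT gates}. With probability at least $1/2$, its error is at most $\opt+\eps$.
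\end{theorem}

By Theorem~\ref{thm:bco}, the exponent is optimal up to logarithmic factors, in the range of parameters covered there.

\begin{proof}
First let $t=0$. Run Theorem~\ref{thm:lv} with accuracy $\eps/2$, and apply Theorem~\ref{thm:interior} with $H=H^n_{\eps/2}$. If the hypothesis is monotone, this changes it only outside $H$. So with probability at least $2/3$ we obtain a monotone circuit of error at most $\opt+\eps$.

We reduce the general case to this one by adding a coordinate for the index $j$ in Fact~\ref{fact:markov}, in the spirit of Ishikawa's layered construction \cite{Ish03}. That coordinate is encoded by the layers of a second cube. Let $K=2^{t+1}-1$ and $r=4K^2\le16n$. For $1\le j\le K$, let $\ell_j=r/2-j$ and $\pi_j=\binom r{\ell_j}2^{-r}$. Put $\pi=\pi_K=\min_j\pi_j$. Since $K=\sqrt r/2$, we have $\pi=\Omega(1/K)$.

Turn each example $(x,y)$ into an example $((x,z),y')$ on $\zo^{n+r}$ as follows. Draw $z\in\zo^r$ uniformly. If $|z|=\ell_j$ for some $j$, then with probability $\pi/\pi_j$ set $y'=y$ for odd $j$ and $y'=1-y$ for even $j$. In all other cases let $y'$ be a fair coin. Write $\err'$ for error with respect to these new examples.

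Let $Z=(z^1\succ\dots\succ z^K)$ be the points of weights $\ell_1,\dots,\ell_K$ on a uniformly random maximal chain of $\zo^r$. Each $z^j$ is uniform on its layer. For a monotone $G:\zo^{n+r}\to\zo$, define
\[
h_{G,Z}(x)=\bigoplus_{j=1}^KG(x,z^j)=\sum_{j=1}^K(-1)^{j+1}G(x,z^j).
\]
The two expressions agree because the bits $G(x,z^j)$ are nonincreasing in $j$. By Fact~\ref{fact:markov}, $h_{G,Z}\in\Ct$. For any bits $u,v$, the indicator of $u\ne v$ equals $v+(1-2v)u$. Using this twice,
\begin{align*}
\err'(G)&=\E[y']+\sum_{j=1}^K\pi_j\cdot\frac{\pi}{\pi_j}\,(-1)^{j+1}\,\E\big[(1-2y)\,G(x,z^j)\big]\\
&=\gamma+\pi\,\E_Z\big[\err(h_{G,Z})\big],
\end{align*}
where $\gamma=\E[y']-\pi\E[y]$ does not depend on $G$.

Let $h^*=m_1\oplus\dots\oplus m_K$ be an optimal function in $\Ct$, written as in Fact~\ref{fact:markov}. Define $G^*(x,z)$ to be $m_j(x)$ if $|z|=\ell_j$, to be $1$ if $|z|>\ell_1$, and to be $0$ if $|z|<\ell_K$. Then $G^*$ is monotone and $h_{G^*,Z}=h^*$ for every $Z$. So $\err'(G^*)=\gamma+\pi\cdot\opt$.

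Run the learner for $t=0$ on the new examples with accuracy $\pi\eps/10$. This takes time $2^{\tilde O(K\sqrt n/\eps)}$. With probability at least $2/3$, it returns a monotone circuit $G$ with $\err'(G)\le\err'(G^*)+\pi\eps/10$. In that case
\[
\E_Z\big[\err(h_{G,Z})-\opt\big]\le\eps/10.
\]
The quantity in brackets is nonnegative, because $h_{G,Z}\in\Ct$. By Markov's inequality, it is at most $\eps$ with probability at least $9/10$ over $Z$. We draw $Z$, hard-wire $z^1,\dots,z^K$ into $K$ copies of $G$, and feed their outputs to the circuit of Fact~\ref{fact:markov}. The result computes $h_{G,Z}$ with $t$ NOT gates.
\end{proof}

\section{The interior circuit and the shallow corrector}\label{sec:constructions}

We first prove Theorem~\ref{thm:interior}. We then describe the corrector as a global procedure, prove that it is correct, and implement it in small depth to obtain Theorem~\ref{thm:shallow}.

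\subsection{Computing the interior}

Fix a band $H=\{x:a\le|x|\le b\}$ and a circuit $c$ of size $s$ and depth $d$. The $j$th \emph{slice} of $c$ is the function $\sigma_j$ that equals $0$ when $|x|<j$, equals $c(x)$ when $|x|=j$, and equals $1$ when $|x|>j$.

\begin{claim}[Berkowitz \cite{Ber82}]\label{claim:slice}
The function $\sigma_j$ has a monotone circuit of size $2s+\poly(n)$ and depth $d+O(\log n)$.
\end{claim}

\begin{proof}
Move all negations to the inputs by De Morgan's laws. This at most doubles the number of AND and OR gates and does not increase the depth. Replace each literal $\neg x_i$ by $\Th_j$ of the other $n-1$ variables, which equals $\neg x_i$ whenever $|x|=j$. The resulting monotone circuit $c_j$ agrees with $c$ on layer $j$, and $\sigma_j=(c_j\wedge\Th_j)\vee\Th_{j+1}$.
\end{proof}

For $a\le j\le b+1$, let $I_j(x)=1$ if and only if $|x|\ge j$ and $c(y)=1$ for every $y\succeq x$ with $|y|\le b$. Each $I_j$ is monotone. Moreover $I_{b+1}=\Th_{b+1}$ and $I_a=\intr_H(c)$.

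\begin{lemma}[Layer recurrence]\label{lem:recurrence}
For all $a\le j\le b$ and all $x\in\zo^n$,
\[
I_j(x)=\sigma_j(x)\wedge\Th_{n-j}\big(I_{j+1}(x\vee e_1),\dots,I_{j+1}(x\vee e_n)\big).
\]
\end{lemma}

\begin{proof}
Note that if $x_i=1$, then the $i$th argument of the threshold is $I_{j+1}(x)$. There are three cases.
\begin{enumerate}
\item $|x|<j$. Both sides are $0$.
\item $|x|=j$. Here $\sigma_j(x)=c(x)$ and $I_{j+1}(x)=0$. So the $j$ arguments with $x_i=1$ are $0$, and the threshold is met exactly when all $n-j$ other arguments are $1$. Every $y\succ x$ satisfies $y\succeq x\vee e_i$ for some $i$ with $x_i=0$. Hence the threshold is met exactly when $c(y)=1$ for all $y\succ x$ with $|y|\le b$. The right side therefore equals $I_j(x)$.
\item $|x|>j$. Here $\sigma_j(x)=1$ and $I_j(x)=I_{j+1}(x)$. If $I_{j+1}(x)=1$, then all $n$ arguments are $1$ by monotonicity, and the threshold is met. If $I_{j+1}(x)=0$, then at least $j+1$ arguments are $0$, and the threshold is not met.\qedhere
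\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interior}]
Build circuits for $I_{b+1},I_b,\dots,I_a$ in turn using Lemma~\ref{lem:recurrence}. A circuit for $I_{j+1}(x\vee e_i)$ is a copy of the circuit for $I_{j+1}$ with its $i$th input set to $1$, so all these circuits are monotone. Let $S_j$ and $D_j$ be their sizes and depths. We have $S_{b+1}=\poly(n)$ and $D_{b+1}=O(\log n)$. By Claim~\ref{claim:slice},
\[
S_j\le nS_{j+1}+2s+\poly(n),\qquad D_j\le\max(d,D_{j+1})+O(\log n).
\]
After $w+1$ steps we get $S_a\le(s+1)\,n^{w+O(1)}$ and $D_a\le d+O((w+1)\log n)$. Every step of the construction is explicit, which gives the time bound.
\end{proof}

\subsection{A global view of the corrector}

Let $H$, $w$, $\Delta$, $k$ and $c$ be as in Theorem~\ref{thm:shallow}.

\begin{definition}[Violation graph]
The graph $V$ has vertex set $H$. It has an undirected edge $\{x,y\}$ whenever $x\prec y$, $c(x)=1$ and $c(y)=0$. For $A\subseteq H$, we write $V[A]$ for the subgraph induced on $A$.
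\end{definition}

Let $\mathcal S$ be the family of nonempty subsets of $[n]$ of size at most $w$, so that $|\mathcal S|<\Delta$. Let $x^{\oplus S}$ denote $x$ with the coordinates in $S$ flipped. Every neighbor of $x$ in $V$ has the form $x^{\oplus S}$ with $S\in\mathcal S$. Hence all degrees in $V$ are less than $\Delta$.

\begin{algorithm}[H]
\caption{The shallow corrector, described globally}\label{alg:peel}
\begin{algorithmic}
\State \textbf{Given:} band $H$, function $c$, number of rounds $k$
\State $A_0\gets H$
\For{$j=1,\dots,k$}
\State $A_j\gets\{x\in A_{j-1}:\text{the degree of $x$ in $V[A_{j-1}]$ is less than }\Delta^{1-j/k}\}$
\EndFor
\State Let $c'(x)=c(x)$ for $x\in A_k$, and $c'(x)=1$ otherwise
\State \Return $\intr_H(c')$
\end{algorithmic}
\end{algorithm}

\subsection{Correctness of Algorithm~\ref{alg:peel}}

\begin{lemma}[Surviving points keep their labels]\label{lem:survive}
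The output of Algorithm~\ref{alg:peel} agrees with $c$ on $A_k$.
\end{lemma}

\begin{proof}
The last round keeps only vertices of degree less than $1$, so $V[A_k]$ has no edges. Let $x\in A_k$. If $c(x)=0$, then $c'(x)=0$, and the interior rejects $x$.

Suppose $c(x)=1$, and let $y\in H$ satisfy $y\succeq x$. If $y\notin A_k$, then $c'(y)=1$ by definition. If $y\in A_k$, then $c'(y)=c(y)=1$, since otherwise $\{x,y\}$ would be an edge of $V[A_k]$. So the interior accepts $x$.
\end{proof}

\begin{lemma}[Few points are erased]\label{lem:erased}
Let $g$ be monotone, and let $B=\{x\in H:c(x)\ne g(x)\}$. Then $|H\setminus A_k|\le2k\Delta^{1/k}|B|$.
\end{lemma}

\begin{proof}
Since $g$ violates no pair, every edge of $V$ has an endpoint in $B$. All degrees in $V[A_{j-1}]$ are less than $\Delta^{1-(j-1)/k}$. For $j=1$ this was noted above, and for $j>1$ it follows from the definition of $A_{j-1}$. So $V[A_{j-1}]$ has at most $|B|\,\Delta^{1-(j-1)/k}$ edges.

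Each vertex erased in round $j$ has degree at least $\Delta^{1-j/k}$ in this graph, and the degrees sum to twice the number of edges. Hence $|A_{j-1}\setminus A_j|\le2\Delta^{1/k}|B|$. Summing over the $k$ rounds proves the lemma.
\end{proof}

\subsection{Shallow implementation}

\begin{claim}[Depth of the rounds]\label{claim:depth}
The indicator function $\alpha_k$ of $A_k$ has a circuit of depth $d+O(k\log\Delta)$.
\end{claim}

\begin{proof}
For $S\in\mathcal S$, let $v_S(x)=1$ if one of the following holds:
\begin{itemize}
\item $x$ is $0$ on all of $S$, $c(x)=1$ and $c(x^{\oplus S})=0$;
\item $x$ is $1$ on all of $S$, $c(x)=0$ and $c(x^{\oplus S})=1$.
\end{itemize}
Each $v_S$ has depth $d+O(\log n)$. When $x$ and $x^{\oplus S}$ both lie in $H$, it indicates whether they are adjacent in $V$. Let $\alpha_j$ be the indicator of $A_j$. Then $\alpha_0$ has depth $O(\log n)$, and
\[
\alpha_j(x)=\alpha_{j-1}(x)\wedge\neg\,\Th_{\lceil\Delta^{1-j/k}\rceil}\Big(\big(\alpha_{j-1}(x^{\oplus S})\wedge v_S(x)\big)_{S\in\mathcal S}\Big).
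\]
The threshold has fewer than $\Delta$ inputs. So the depth of $\alpha_j$ is at most $O(\log\Delta)$ plus the larger of $d$ and the depth of $\alpha_{j-1}$. The claim follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shallow}]
By Claim~\ref{claim:depth}, the function $c'=c\vee\neg\alpha_k$ has depth $d+O(k\log\Delta)$. By Theorem~\ref{thm:interior}, $\intr_H(c')$ has a monotone circuit $M$ whose depth is larger by only $O(w\log n)=O(\log\Delta)$. By Lemma~\ref{lem:survive}, $M$ agrees with $c$ on $A_k$. Lemma~\ref{lem:erased} bounds the number of other points of $H$.
\end{proof}

\appendix
\section{Standard proofs}

\subsection{Proof of Lemma~\ref{lem:smoothing}}\label{app:smoothing}

We use basic Fourier analysis; see \cite{OD14}. Let $\tau=\eps/(6\sqrt n)$. Obtain $y$ from $x$ by resampling each coordinate independently with probability $\tau$, and let $F(x)=\E[f(y)]\in[0,1]$. Applying the same resampling to two comparable inputs shows that $F$ is monotone.

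Each coordinate is flipped with probability $\tau/2$. A monotone function has total influence $\sum_i\Pr_x[f(x)\ne f(x^{\oplus\{i\}})]\le\sqrt n$. Passing from $x$ to $y$ one coordinate at a time therefore gives
\[
\E|f-F|=\Pr[f(x)\ne f(y)]\le\frac\tau2\sqrt n=\frac\eps{12}.
\]

The Fourier coefficients of $F$ are $\hat F(S)=(1-\tau)^{|S|}\hat f(S)$. Let $D=\lceil\lambda/\tau\rceil$. Form a polynomial $p$ by discarding the coefficients with $|S|>D$ and rounding the others to multiples of $2^{-3n}$. By Parseval's identity, the discarded part has $L_2$ norm at most $(1-\tau)^D\le e^{-\lambda}$. The rounding changes each value by at most $4^{-n}\le e^{-\lambda}$. So $\E|F-p|\le2e^{-\lambda}$.

For $\theta$ uniform in $[0,1]$, let $g_\theta=\mathbf 1[F>\theta]$ and $c_\theta=\mathbf 1[p>\theta]$. Every $g_\theta$ is monotone, and
\[
\E_\theta\norm{f-g_\theta}=\E|f-F|\le\eps/12,\qquad
\E_\theta\norm{g_\theta-c_\theta}\le\E|F-p|\le2e^{-\lambda}.
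\]
By Markov's inequality, each distance exceeds three times its bound with probability at most $1/3$. Fix a $\theta$ for which neither does, and take $g=g_\theta$ and $c=c_\theta$.

Finally, $2^{3n}p(x)$ is a sum of at most $(n+1)^D$ integers of $O(n)$ bits. Each is a constant whose sign is chosen by a parity of input bits. Carry-save addition, followed by a comparison with a constant, computes $c$ in depth $O(D\log n)=O(\lambda\sqrt n\log n/\eps)$. \qed

\subsection{Proof of Corollary~\ref{cor:product}}\label{app:product}

We may assume $\eps\ge1/n$, since otherwise the OR of the minterms meets both bounds. Let $\ell=\lceil\log_2(2n/\eps)\rceil=O(\log n)$. For each $i$, choose an integer $1\le a_i<2^\ell$ such that $a_i2^{-\ell}$ is within $2^{-\ell}$ of $\Pr_\mu[x_i=1]$. The product distribution $\mu'$ with biases $a_i2^{-\ell}$ is within $\eps/2$ of $\mu$ in total variation.

Let $\phi_i:\zo^\ell\to\zo$ accept the strings whose binary value is at least $2^\ell-a_i$. This function is monotone and has mean $a_i2^{-\ell}$. So $F(u_1,\dots,u_n)=f(\phi_1(u_1),\dots,\phi_n(u_n))$ is a monotone function of $n\ell$ bits. Let $M$ be a monotone approximator with $\norm{M-F}\le\eps/2$, from Theorem~\ref{thm:circuits} or Theorem~\ref{thm:formulas}.

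By Harris's inequality \cite{Har60}, the uniform distribution on $\phi_i^{-1}(1)$ stochastically dominates the uniform distribution on $\phi_i^{-1}(0)$. By Strassen's theorem \cite{Str65}, there is then a random pair $u_i^0\preceq u_i^1$ in which $u_i^\beta$ is uniform on $\phi_i^{-1}(\beta)$ for $\beta\in\zo$. Draw these pairs independently, and let $u(x)=(u_1^{x_1},\dots,u_n^{x_n})$.

We always have $F(u(x))=f(x)$. When $x\sim\mu'$ and the pairs are random, $u(x)$ is uniform. Hence some fixed choice of the pairs satisfies $\Pr_{x\sim\mu'}[M(u(x))\ne f(x)]\le\eps/2$. For this choice, each bit of $u(x)$ is $0$, $1$ or a variable $x_i$. So $M(u(x))$ is a monotone circuit with no more size or depth than $M$, and its error under $\mu$ is at most $\eps$. \qed

\subsection{Proof of Fact~\ref{fact:markov}}\label{app:markov}

Markov's theorem \cite{Mar58} implies that a function $h\in\Ct$ drops from $1$ to $0$ at most $2^t-1$ times along any increasing chain. Let $\delta(x)$ be the largest number of drops along a chain that ends at $x$, and let $L(x)=2\delta(x)+h(x)\le K$. If $x\preceq y$, then $\delta(y)\ge\delta(x)$, and the inequality is strict when $h(x)=1$ and $h(y)=0$. So $L$ is monotone. The functions $m_j=\mathbf 1[L\ge j]$ are then monotone and nested, and their parity is $L\bmod2=h$.

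For the converse we use induction on $t$. When $t=0$ there is a single bit. When $t\ge1$, let $m_1\ge\dots\ge m_K$ be the bits and let $q=2^t$. Using one NOT gate, compute
\[
m'_j=(m_q\wedge m_{q+j})\vee(\neg m_q\wedge m_j)\qquad\text{for }1\le j\le q-1.
\]
These $2^t-1$ bits are sorted. Their sum is $\sum_jm_j-q\,m_q$, which has the same parity as $\sum_jm_j$ because $q$ is even. By induction, their parity can be computed with $t-1$ further NOT gates. The total number of gates is $O(K)$. \qed

\end{document}
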